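# Failure of meromorphic continuation for generic dispersing billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Sinai billiards on the two-torus with finite horizon and $C^\infty$ scatterers. We show that for a generic table the Laplace transform of the correlations of smooth observables has no meromorphic continuation to $\mathbb C$, both for the flow and for the collision map. This gives a lower bound on the essential spectral radius that holds on every Banach space containing the test functions. We also show that the Ruelle zeta function and the Laplace transform of the flat trace generically have natural boundaries.

## 1. Introduction

We prove that the global theory of resonances and zeta functions of Anosov flows does not carry over to dispersing billiards.

For a $C^\infty$ Anosov flow on a closed manifold, the Laplace transform of the correlation of two smooth functions is meromorphic in $\mathbb C$ [BL07], [FS11]. Its poles are the Pollicott–Ruelle resonances. Together with the Atiyah–Bott–Guillemin trace formula, this leads to the meromorphic continuation of the Ruelle zeta function asked for by Smale [S67], [GLP13], [DZ16], and to topological information at $s=0$ [DZ17]. Open billiards without grazing trapped rays behave in the same way [CP22], [DSW24].

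In a closed dispersing billiard, grazing rays are dense. Demers–Zhang [DeZ11] proved quasi-compactness for the collision map. Baladi–Demers–Liverani [BDL18] obtained discrete spectrum for the flow in a narrow strip, and listed zeta functions among the open problems; see also the survey [DL26]. Kangabire [K26] recently computed the flat trace at a closed trajectory that grazes once. These works leave open whether the continuation can be pushed to the whole plane.

In the negative direction, discontinuities force essential spectrum for certain piecewise expanding maps, on spaces embedded in $L^\infty$ or $BV$ [BCJ22], [BCC23]. Butterley–Canestrari–Castorrini ask whether there is a lower bound for Sinai billiards that holds on every useful space of distributions [BCC23, Question 2].

Our setting is the following. A *table* $Q$ is the complement in $\mathbb T^2$ of finitely many open convex scatterers with disjoint closures and $C^\infty$ boundaries of positive curvature. We assume *finite horizon*: every line meets a scatterer. Tables form a Baire space in the $C^\infty$ topology, and *generic* means outside a meagre set.

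Let $\varphi^t$ be the billiard flow on $M=Q\times\mathbb S^1$. Let $\mathcal F$ be the collision map on $\mathcal M=\partial Q\times[-\frac\pi2,\frac\pi2]$, and $\mu$ its smooth invariant probability measure.

**Theorem 1.** *Every table has a neighborhood $\mathcal U$ and a number $A<\infty$ such that the following holds for generic $Q\in\mathcal U$.*

1. *There are $f,g\in C_c^\infty(M^\circ)$ such that $\int_0^\infty e^{-st}\int_M(f\circ\varphi^t)\,g\,dx\,dt$ has no meromorphic continuation to $\{\operatorname{Re}s>-A\}$.*
2. *There are $f,g\in C_c^\infty(\mathcal M^\circ)$ such that $\sum_{n\ge0}z^n\int(f\circ\mathcal F^n)\,g\,d\mu$ has no meromorphic continuation to $\{|z|<e^A\}$.*

In particular, these correlations have no resonance expansion with remainder $O(e^{-At})$ or $O(e^{-An})$. Pairing the resolvent with $f$ and $g$ gives the next statement, which answers the question of [BCC23] for generic tables.

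**Corollary 2.** *Let $Q$ be as in Theorem 1. Let $\mathcal B\supset C_c^\infty(\mathcal M^\circ)$ be any Banach space on which pairing with each test function is continuous. If $\mathcal L$ is bounded on $\mathcal B$ and $\langle\mathcal L^ng,f\rangle=\int(f\circ\mathcal F^n)g\,d\mu$ for all test functions, then the essential spectral radius of $\mathcal L$ is at least $e^{-A}$.*

*Likewise, if the flow acts as a strongly continuous semigroup on such a space over $M^\circ$, the resolvent of its generator is not meromorphic in $\{\operatorname{Re}s>-A\}$.*

We turn to closed trajectories. Call a trajectory *regular* if it has no tangency. For large $\operatorname{Re}s$ put
$$
Z_Q(s)=\sum_\gamma T_\gamma^\#e^{-sT_\gamma},\qquad 
Z_Q^\flat(s)=\sum_\gamma\frac{T_\gamma^\#e^{-sT_\gamma}}{|\det(I-\mathcal P_\gamma)|}.
$$
The sums run over regular oriented closed trajectories, with period $T_\gamma$, primitive period $T_\gamma^\#$ and linearized Poincaré map $\mathcal P_\gamma$. Thus $Z_Q$ is the logarithmic derivative of the Ruelle zeta function, and $Z_Q^\flat$ is the Laplace transform of the periodic orbit side of the trace formula.

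The *exponent* of $\gamma$ is $T_\gamma^{-1}\log|\Lambda_\gamma|$, where $\Lambda_\gamma$ is the expanding eigenvalue of $\mathcal P_\gamma$. Let $\chi(Q)$ be the infimum of the exponents. It is finite, since a shortest segment between two scatterers gives a regular closed trajectory.

**Theorem 3.** *For a generic table, $Z_Q$ cannot be continued meromorphically along any path to a point with $\operatorname{Re}s\le0$. Nor can $Z_Q^\flat$ be continued along any path to a point with $\operatorname{Re}s<-\chi(Q)$.*

So the analogue of Smale's conjecture fails for Sinai billiards, and the zeta function generically has no meromorphic germ at $s=0$.

Both theorems come from varying the table. If continuation held on a non-meagre set, it would hold with uniform bounds on an open set of tables. Any singularity in the dependence on the table would then inherit the continuation.

For $Z_Q$ and $Z_Q^\flat$ the singularity is a jump, which occurs when a closed trajectory grazes. The factor $\frac12$ in the formula of [K26] is the midpoint of this jump. For correlations the singularity occurs when a trajectory grazes three times, and most of our work goes into separating it from all other tangencies.

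Along the way we show that tables with a grazing closed trajectory are dense. Such density was conjectured for dispersing billiards by Turaev–Rom-Kedar [TR98]; see [O19] for a conditional result on circular scatterers. The family of orbits created by such a trajectory was described by Hansen [H93].

**Organization of the paper.** §2 fixes notation. §3 constructs tables with prescribed tangencies. §4 proves a non-degeneracy property of all other tangencies, and §5 uses it to expand the correlations. The theorems are proved in §6, and §7 discusses what remains open.

## 2. Setup

We work with lifts to $\mathbb R^2$. Write $e(\theta)=(\cos\theta,\sin\theta)$ and $e^\perp(\theta)=e(\theta+\frac\pi2)$, and let $\|\cdot\|_k$ be the $C^k$ norm. A table is described by the support functions $h$ of its scatterers. The boundary point with outer normal $e(\psi)$ is
$$y(\psi)=h(\psi)e(\psi)+h'(\psi)e^\perp(\psi),\qquad y'=Re^\perp,\quad R=h+h''>0.$$
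By finite horizon, no straight segment in $Q$ contains two lifts of the same point.

Fix a table $Q_0$ and a small neighborhood $\mathcal U$ of it on which $\|h\|_{20}$ is bounded. A constant is *uniform* if it depends only on $\mathcal U$. Constants denoted $C$ are uniform whenever they occur in an exponent or are raised to the power $n$.

At a reflection, let $c>0$ be the cosine of the angle with the normal. Tangencies are not counted as reflections. By finite horizon there is $c_0>0$ such that reflections with $c\ge3c_0$ occur with bounded gaps on every trajectory. Let $d_0$ be smaller than all distances between scatterers. A *sample point* is a phase point reached at time $d_0/2$ after such a reflection.

Using the table $Q_0$, define two compact sets of phase points.

- $\mathcal K$ consists of the points reached at a time in $[\frac14d_0,\frac34d_0]$ after a reflection with $c\ge c_0$.
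- $\mathcal K'$ is defined in the same way with $[\frac13d_0,\frac23d_0]$ and $c\ge2c_0$.

If $\mathcal U$ is small, then for each $Q\in\mathcal U$ the sample points lie well inside $\mathcal K'$. Moreover, every point of $\mathcal K$ follows a reflection with $c\ge c_0/2$ by a time less than $d_0$. Choose $\tau\in(0,1)$ so that the scatterers are more than $10\tau$ from each other and from $\mathcal K$.

We prove the two parts of Theorem 1 together. The *clock* $|\sigma|$ of a trajectory segment $\sigma$ is its length in the *flow case*, and its number of reflections in the *map case*. The two clocks are comparable on long segments.

Put $\check g(q,\theta)=g(q,\theta+\pi)$. For smooth $f,\check g$ supported in $\mathcal K$ and $\operatorname{Re}s>0$, let
$$\mathcal C_Q(s;f,g)=\int_0^\infty\!\!\int_M e^{-s|\sigma_{x,t}|}f(\varphi^tx)g(x)\,dx\,dt,$$
where $\sigma_{x,t}$ is the segment from $x$ to $\varphi^tx$.

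In the map case, integrate $f$ over the time $d_0$ after a reflection and $g$ over the time $d_0$ before it. This gives $\bar f,\bar g\in C_c^\infty(\mathcal M^\circ)$. Up to an additive constant and a positive factor, $\mathcal C_Q$ equals $\sum_ne^{-s(n+1)}\int(\bar f\circ\mathcal F^n)\bar g\,d\mu$. So it suffices to study $\mathcal C_Q$ in both cases.

A *flight* is a piece of trajectory between consecutive reflections. It has a *miss* where it passes at a distance $d\in[0,\tau)$ from a scatterer other than those at its ends. An *encounter* is a reflection or a miss, and its *margin* is $c$ or $d$ respectively.

The reflected line depends on the incoming line through a square root of its distance from tangency. This gives the following standard estimates for the passage through one encounter, jointly in the initial point and in the parameters of a smooth family of tables.

**(E)** The passage is $\frac12$-Hölder. If the margin is $m>0$, it is smooth on a ball of radius $m^2/C$. There its derivatives of order $1\le k\le5$ are bounded by $Cc^{1-2k}$ at a reflection and by $C$ at a miss.

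## 3. Billiard trajectories and tangencies

### 3.1. The equations of a trajectory

We use the directions $\theta_j$ of the flights as unknowns, as in the support function formalism of [BM17]. Choose them so that $\theta_j-\theta_{j-1}=2\delta_j\in(0,2\pi)$. The $j$-th reflection then has $c_j=\sin\delta_j$ and occurs at $y_j=y(\psi_j)$, where $\psi_j=\frac12(\theta_{j-1}+\theta_j+\pi)$.

For a given sequence of scatterers, a trajectory satisfies
$$E_j(\theta,h):=\langle y_{j+1}-y_j,e^\perp(\theta_j)\rangle=0.\tag{3.1}$$
These equations are affine in $h$ and smooth in $\theta$, also at $c_j=0$. Differentiating gives $\partial_\theta E=-H$, where
$$(Hz)_j=\tau_jz_j+b_j(z_{j-1}+z_j)+b_{j+1}(z_j+z_{j+1}),$$
$$\tau_j=\langle y_{j+1}-y_j,e(\theta_j)\rangle,\qquad b_j=\tfrac12R(\psi_j)c_j .$$

We use the system either cyclically or with one of the following conditions at each end.

- The endpoint is a given point.
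- The end is a miss with given distance $d$. The endpoint is then $y(\psi)+d\,e(\psi)$, with $\psi=\theta\pm\frac\pi2$.
- The end is a reflection with given $\delta$.

In all three cases $H$ has the form above with $b=0$ at that end. In the third case $Rc\ge0$ is added to $\tau_j$.

**Lemma 3.1.** *Suppose that $\tau_j\ge\tau/2$ and $b_j\ge0$. Then $\|H^{-1}\|_{\ell^\infty\to\ell^\infty}\le2/\tau$. If $(Hz)_j=0$ for $0\le j<n$ and $b_0z_{-1}=0$, then*
$$|z_{j-1}|\le\frac{b_j}{b_j+\tau/2}|z_j|\qquad(1\le j\le n).\tag{3.2}$$
*The same holds with the order of the indices reversed.*

*Proof.* For the first claim, evaluate $Hz$ where $|z_j|$ is largest. For the second, assume inductively that $b_{j-1}|z_{j-2}|\le b_{j-1}|z_{j-1}|$. Row $j-1$ then gives $(\tau_{j-1}+b_j)|z_{j-1}|\le b_j|z_j|$. ∎

The factor in (3.2) is at most $\min(\lambda,C_1c_j)$, with uniform $\lambda<1$ and $C_1$. We record two consequences of the lemma.

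First, the $\theta_j$ depend smoothly on the end data and on the parameters of the table, with derivatives bounded independently of the number of reflections.

Second, two closed trajectories with the same scatterers and sufficiently close angles coincide, by the mean value theorem. So there are at most $C^n$ closed trajectories with $n$ reflections, and $Z_Q$, $Z_Q^\flat$ converge on a right half-plane uniformly in $Q\in\mathcal U$.

The linearized equations can also be written for the transversal displacement $J(t)$, with orientation carried through the reflections. This *Jacobi field* is affine on flights, and $J'$ jumps by $J/b_j$ at the $j$-th reflection. Hence $|J|$ is convex, and it is not a nonzero constant across a reflection. We say that tangencies lie *on the same side* if they do so for this orientation.

### 3.2. Generic tables

A boundary point is *double* for a piece of trajectory if it is touched twice with different values of $c$, where $c=0$ at a tangency. We shall use two kinds of *polygon*.

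- A *closed polygon* is a closed trajectory with exactly one tangency.
- An *open polygon* is a segment with exactly three tangencies, two of which are its ends.

In both cases we require the *vertices*, that is the points of contact with $\partial Q$, to be distinct in $\mathbb T^2$. The *central vertex* is the tangency that is not an end. The proof of the next lemma uses the dimension count of Petkov–Stoyanov [PS17].

**Lemma 3.2.** *(a) On a generic table, no closed trajectory and no segment with two tangent ends has a double point.*

*(b) A table with a polygon $P$ can be perturbed arbitrarily little, together with $P$, so that:*

1. *a tangency that lies between two other tangencies of a trajectory is at the central vertex of $P$;*
2. *no trajectory has infinitely many double points.*

*Proof.* Let $X\subset(\mathbb T^2\times\mathbb S^1)^k$ be a countable union of submanifolds of dimension less than $2k$. Then a generic table has no $k$ distinct boundary points which, with their normals, form an element of $X$. Indeed, such $k$-tuples form a $k$-dimensional submanifold, and bump functions move them in all transversal directions. The same holds among tables with prescribed points and normals at the vertices of $P$, for $k$-tuples avoiding these vertices.

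There are countably many combinatorial types of segments, so we treat one type at a time.

(a) All the normals are determined by the positions of the $k$ distinct vertices. Let $y$ be a double point. Let $z_1,z_2$ and $z_3,z_4$ be the adjacent vertices at the two visits, taking one neighbor twice at a tangency. Equality of the two normals gives, in complex notation,
$$\frac{(z_1-y)(z_2-y)}{(z_3-y)(z_4-y)}\in\mathbb R.\tag{3.3}$$
No $z_i$ is a lift of $y$, and the two pairs are disjoint. So the left side is a nonconstant rational function of $y$, and the configurations have dimension less than $2k$.

(b) The polygons near $P$ form a manifold $\mathcal V$, defined by the collinearity of the central vertex with its two neighbors. Since the vertices are distinct, each of these polygons is realized by a nearby table.

For (1), take a segment containing three consecutive tangencies and ending at the outer two. Its normals are determined by its vertices, and its middle tangency is collinear with the two adjacent vertices. Regard this as an equation on $\mathcal V\times\mathbb R^{2k}$, where $k$ counts the vertices not belonging to $P$.

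If the equation holds identically, its three points are those in the definition of $\mathcal V$, since any other vertex moves freely. Moving the line through these three points, and moving the points along it, shows that their lifts agree with those in $P$ up to a common translation. So the middle tangency is the central vertex. In all other cases, for almost every element of $\mathcal V$ the solutions in $\mathbb R^{2k}$ have dimension less than $2k$. Fix such an element, and take a generic table realizing it.

For (2), note that by (1) a trajectory has tangencies at no more than three points. If it has infinitely many double points, choose three of them at which it only reflects and which are not vertices of $P$. Choose each one outside the equations (3.3) of the earlier ones. The three equations then have codimension three. A finite segment containing these visits has at most two undetermined normals, at its ends. Its configurations therefore have dimension at most $2k-3+2$. ∎

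### 3.3. Creating tangencies

We use two known facts about $\mathcal F$. They hold for each table, with some $\lambda_0<1$.

**(M)** *Multiple mixing* [CM06, Theorem 7.41]. Let $f_0,\dots,f_k$ be Lipschitz, let $n_0\le\dots\le n_k$, and put $F_j=f_j\circ\mathcal F^{n_j}$. For $i<k$,
$$\Big|\int\prod_jF_j\,d\mu-\int\prod_{j\le i}F_j\,d\mu\int\prod_{j>i}F_j\,d\mu\Big|\le C_k\lambda_0^{\,n_{i+1}-n_i}\prod_j\|f_j\|_{\rm Lip}.$$

**(G)** *Growth lemma with bounded distortion* [CM06, Theorem 5.52, Lemma 5.27 and §7.4]. Let $W$ be a short unstable curve of bounded curvature on which $c$ is bounded below. If a set $X$ meets every unstable curve in length at most $w$, then
$$|W\cap\mathcal F^{-n}X|\le Cw(|W|+\lambda_0^n).$$
The same holds for stable curves and $\mathcal F^{-1}$.

**Proposition 3.3.** *Let $Q$ be as in Lemma 3.2(a), and let $\gamma_0$ be a regular closed trajectory. Every neighborhood of $Q$ contains:*

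*(a) a table with an open polygon whose three tangencies lie on the same side;*

*(b) tables with closed polygons of arbitrarily large length and of exponent arbitrarily close to that of $\gamma_0$.*

*Proof.* Suppose the neighborhood contains a $C^l$ ball, with $l\ge2$. Let $m>0$ be small, let $w=m^{1/(l+1)}$, and let $n$ be an even integer close to $\log^2m$. We find trajectories with misses of margin about $m$ whose reflections stay $w$ away from the missed points. A bump of height $O(m)$ and width $w/10$ then makes such a miss tangent without moving the trajectory. Its $C^l$ norm is $O(w)$.

**Step 1: Choice of the points.** Consider the trajectories tangent to one scatterer with a fixed orientation, parametrized by the point of tangency. Their Jacobi field vanishes only at that point and grows exponentially. So the other reflection points and the distances to the other scatterers move with nonzero speed.

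It follows that having no second tangency within a given number of reflections is an open dense condition, while trajectories with some second tangency, in either time direction, are dense. A reflection point cannot coincide with the point of tangency on a whole arc, because a later tangency would then contradict Lemma 3.2(a).

Fix a closed arc on which the first three flights in both directions have no other tangency. Let $n_0$ be large, depending on this arc. Choose distinct points $p_1,p_2,p_3$ in the arc, not on $\gamma_0$, whose tangent trajectories have no other tangency and no reflection at any $p_i$ within $n_0+1$ reflections in either direction.

**Step 2: Avoiding small margins.** Let $X^+\subset\mathcal M$ be the set of reflections satisfying at least one of the following:

- the base point is within $w$ of some $p_i$;
- $c\le w$;
- the following flight has a miss of margin at most $w$.

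Define $X^-$ in the same way with the preceding flight, and put $\beta^\pm=\max(0,1-\operatorname{dist}(\cdot,X^\pm)/w)$. Along an unstable curve, the base point, the angle and the distance of the outgoing line to a scatterer ahead all change at a speed bounded below. So $\operatorname{supp}\beta^+$ meets unstable curves in length $O(w)$. The same holds for $\beta^-$ and stable curves.

Let $A_i\ge0$ be a bump function on the box of reflections whose following flight misses the scatterer, with the chosen orientation, within $w/10$ of $p_i$ and with margin in $(m/2,m)$. The level curves of the margin have length comparable to $w$. They become unstable under $\mathcal F^2$ and stable under $\mathcal F^{-1}$. By Step 1 and (G), the ratio $\int A_i(\beta^+\circ\mathcal F^k)/\int A_i$ is zero for $1\le k<n_0$ and $O(w+\lambda_0^k)$ afterwards. The past is treated in the same way. For large $n_0$ and then small $m$ we obtain
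$$\sum_{k=1}^{n}\int A_i\,(\beta^+\circ\mathcal F^k)\,d\mu+\sum_{k=0}^n\int A_i\,(\beta^-\circ\mathcal F^{-k})\,d\mu\le\frac1{10}\int A_i\,d\mu.\tag{3.4}$$

Let $A_0$ be a bump of radius $m^2$ at a reflection of $\gamma_0$. It also satisfies (3.4). To see this, cover its support by unstable segments of length comparable to $m^2$. Until they reach a small fixed length, their images stay near $\gamma_0$, where $\beta^\pm=0$ and distortion is bounded. After that, (G) gives the bound $O(w)$ for each term. Use stable segments for the past.

Place three of these bumps at the times $0,n,2n$. Attach each time $0\le k\le2n+1$ to the nearest of these three times. Put $\beta_k=\beta^+$ if $k$ comes after that time, and $\beta_k=\beta^-$ otherwise. All Lipschitz norms and inverse masses are polynomial in $1/m$, whereas $\lambda_0^{n/2}$ is smaller than any power of $m$. So (M) and (3.4) give
$$\int A_i\,(A_j\circ\mathcal F^n)(A_{j'}\circ\mathcal F^{2n})\Big(1-\sum_k\beta_k\circ\mathcal F^k\Big)d\mu>0.$$
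Thus a set of trajectories of positive measure visits the three supports, has all other margins at least $w$, and has no reflection within $w$ of any $p_i$.

**Step 3: Conclusion.** For (a), use $A_1,A_2,A_3$. Almost every trajectory has distinct reflection points, since later base points are strictly monotone in the initial angle. Three bumps on the boundary now produce an open polygon. Its tangencies lie on the same side because $n$ is even.

For (b), use $A_0,A_1,A_0$ and append many periods of $\gamma_0$. This solves the cyclic system (3.1) up to $O(m^2)$. By Lemma 3.1 and the implicit function theorem there is an exact solution within $O(m^2)$ in $\ell^\infty$. It is a regular closed trajectory with one margin in $(m/3,2m)$ and all others at least $w/2$. Its exponent approaches that of $\gamma_0$ as the number of periods tends to infinity and then $m\to0$.

Having only one small margin, this trajectory is primitive and does not retrace itself. By Lemma 3.2(a), its reflection points are therefore distinct. One bump on the boundary makes it a closed polygon. ∎

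## 4. Non-degeneracy of the other tangencies

In this section and the next, $h_*\in\mathcal U$ has an open polygon $P$ with tangencies $x_1,x_2,x_3\in M$ on the same side, and satisfies Lemma 3.2(b). The full trajectory through $P$ then has no further tangency, and no closed trajectory has a tangency.

We consider the tables
$$h_{a,\xi}=h_*+au_0+\sum_{i=1}^l\xi_iu_i,\qquad\|u_i\|_{20}\le1.$$
Here $u_0$ is a negative constant near the central vertex and zero near the other vertices. The functions $u_1,\dots,u_l$, chosen below, vanish near all the vertices. Thus $P$ persists when $a=0$.

### 4.1. Trajectories near the polygon

A *central piece* is a piece of trajectory close to $P$ that runs from just after $x_1$ to just before $x_3$. Let $\eta_1,\eta_3$ be the signed distances of its first and last lines from the scatterers at $x_1,x_3$. They are negative when the trajectory reflects there.

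**Lemma 4.1.** *There is a linear form $L=\alpha_0a+\alpha_1\eta_1+\alpha_3\eta_3$ with positive coefficients, and a constant $\alpha>0$, with the following properties. The central pieces that miss at $x_2$ are smoothly parametrized by $\eta=(\eta_1,\eta_3)$ and have margin $L+O(a^2+|\eta|^2)$ there. Those that reflect at $x_2$ have margin $\alpha L+O(a^2+|\eta|^2)$. In particular, every central piece satisfies*
$$L\ge-C(a^2+|\eta|^2).\tag{4.1}$$

*Proof.* Each case is a boundary value problem as in §3.1, so we only need its linearization. Orient $J$ so that the three scatterers lie on the negative side.

For a miss, $J$ is the Jacobi field with values $\eta_i$ at $x_i$. By convexity its value at $x_2$ is $\alpha_1\eta_1+\alpha_3\eta_3$ with $\alpha_i>0$. The scatterer recedes by $\alpha_0a$.

For a reflection, the displacement at $x_2$ must be $-\alpha_0a$. The linearization is therefore $J-LJ_2$, where $J_2$ is the broken Jacobi field with values $0,1,0$ at $x_1,x_2,x_3$. The slope of $J_2$ jumps by some $-2\alpha<0$ at $x_2$. So the deflection is $2\alpha L$ to first order. ∎

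### 4.2. Transversality

An *arm* is a piece of trajectory that starts at a marked encounter and runs forward or backward through $n$ further reflections. It has *size* $\vartheta$ in either of two cases.

- It ends at a miss of margin at most $\vartheta$.
- It ends with its $n$-th reflection and carries integer *weights* $k_j\ge0$ such that $c_j\le2^{-k_j}$ and $\prod_j\min(\lambda,C_12^{-k_j})\le\vartheta$.

A *pinch of size $\vartheta$* is an encounter of margin at most $\vartheta$ together with two opposite arms of size $\vartheta$. Each arm determines its initial direction up to $O(\vartheta)$, so a pinch imposes a condition on the table.

Two pinches have the same *type* if they have the same scatterers, ends, sides of tangency and weights, and their angles $\theta_j$ differ by at most a small uniform $\epsilon_0$. A pinch is *special* if, up to time reversal, it contains a central piece, is marked at $x_2$, and either reflects or ends at each of $x_1,x_3$.

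**Proposition 4.2.** *One can choose $u_1,\dots,u_l$ and a small ball $\Xi\subset\mathbb R^l$ about $0$ so that the following holds for small $\vartheta$. Take any family of non-special pinches of size $\vartheta$, pairwise of the same type, in tables $h_{a,\xi}$ with $|a|\le\vartheta$ and $\xi\in\Xi$. Then the values of $\xi$ that occur lie in a set of measure at most $C\vartheta$.*

*Proof.* **Step 1: Comparing two pinches.** Let $\sigma,\sigma'$ be pinches of the same type, in tables $h,h'$. Consider one arm, and put $z=\theta'-\theta$. Impose exact tangency at the marked encounter, and at the final miss if there is one. The equations (3.1) then hold up to $O(\vartheta)$. Subtracting them gives
$$\bar Hz=\dot E(h'-h)+O(\vartheta).\tag{4.2}$$
Here $\bar H$ is the average of $H$ along the segment from $\theta$ to $\theta'$, and $\dot E=\partial_hE(\theta',\cdot)$.

For small $\epsilon_0$, the matrix $\bar H$ satisfies Lemma 3.1, and the factors in (3.2) are at most $\min(\lambda,C_12^{-k_j})$. If the arm ends with a reflection, $z_n$ is a free boundary value, and by (3.2) it changes $z_0$ by $O(\vartheta)$.

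Let $v$ solve $\bar Hv=(1,0,0,\dots)$ with zero boundary value. Then $|v_j|\le C\lambda^j$. Since $\bar H$ is symmetric, the two arms give
$$z_0^\pm=\ell^\pm(h'-h)+O(\vartheta),\qquad\ell^\pm(u)=\sum_jv_j\dot E_j(u).$$
The initial directions of the arms are opposite up to $O(\vartheta)$. So $\ell_{\sigma\sigma'}=\ell^+-\ell^-$ satisfies
$$|\ell_{\sigma\sigma'}(h'-h)|\le C\vartheta.\tag{4.3}$$

**Step 2: Limits.** Take a sequence of such pairs, non-special, with $\vartheta\to0$ and $h,h'\to h_*$. Pass to a subsequence along which each scatterer and each angle converges. Cut each arm at the first $j$, if there is one, with $\bar b_j\to0$. Both $c_j$ and $c_j'$ tend to zero there.

By (4.2) and (3.2), $z_j\to0$ before the cut. So $\sigma$ and $\sigma'$ have the same limit arms. Each limit arm is a piece of trajectory of $h_*$ that is infinite or ends at a tangency. The $v_j$ converge to the bounded solution of the limit system before the cut, and to zero after it. Hence $\ell_{\sigma\sigma'}$ and $\ell_{\sigma\sigma}$ converge to the same functional $\ell$.

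At least one limit arm is infinite. Otherwise Lemma 3.2(b) would identify the three tangencies with $x_1,x_2,x_3$, and the pinches would eventually be special.

**Step 3: The functional $\ell$ is not supported on the vertices of $P$.** It is an absolutely convergent sum of multiples of $u(\psi_j)$ and $u'(\psi_j)$. Testing on shrinking bumps, we see that it suffices to find a point, not a vertex, at which the total coefficient of $u'$ is nonzero.

The $j$-th reflection of an arm contributes the coefficient $\pm c_j(v_{j-1}+v_j)$. By the equation for $v$, on an infinite arm this equals $\pm2J(t_j)/R(\psi_j)$. Here $t_j$ is the time of the reflection and $J$ is the bounded Jacobi field with $J(0)=1$. By convexity, $|J|$ is positive and strictly decreasing.

The limit trajectory is not closed, so an infinite arm has infinitely many distinct reflection points. All but finitely many of them are neither double nor vertices of $P$. Such a point can be visited twice only with reversed velocity. In that case the trajectory is symmetric about a unique perpendicular reflection.

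If there is no such symmetry, or if only one arm is infinite, distant points are visited once by the arms, and we are done. Otherwise suppose that the perpendicular reflection is at time $t_*$ on the arm $+$. A point visited at time $t$ by the arm $-$ is visited at time $t+2t_*$ by the arm $+$, and
$$|J^+(t+2t_*)|=|J^+(2t_*)|\,|J^-(t)|<|J^-(t)|.$$
So the two contributions do not cancel.

**Step 4: Compactness.** The functionals $\ell_{\sigma\sigma'}$ are uniformly bounded on $C^1$, so their limits form a weakly compact set. By Step 3 there are $u_1,\dots,u_l$ vanishing near the vertices, and $c_*>0$, such that $\max_i|\ell(u_i)|>3c_*$ for every limit $\ell$. By Step 2, for small $\Xi$ and $\vartheta$,
$$\max_i|\ell_{\sigma\sigma}(u_i)|\ge2c_*,\qquad\max_i|\ell_{\sigma\sigma'}(u_i)-\ell_{\sigma\sigma}(u_i)|\le c_*.$$
Split the family according to an index $i$ that realizes the first inequality. By (4.3), two parameters $\xi,\xi'$ from the same part satisfy $|\xi_i-\xi_i'|\le C\vartheta+C\sum_{j\ne i}|\xi_j-\xi_j'|$. So each part lies within $C\vartheta$ of a Lipschitz graph. ∎

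### 4.3. A Diophantine property

Call a piece of trajectory *$\rho$-pinned* if it has a miss of margin at most $\rho$, or if the product of the $c_j$ over its reflections is at most $\rho$.

**Corollary 4.3.** *There is a uniform $\kappa>0$ such that the following holds for almost every $\xi\in\Xi$, all sufficiently small $\rho\in2^{-\mathbb N}$, and $|a|\le\rho$. Suppose a segment of length at most $\kappa\log(1/\rho)$ has an encounter of margin at most $\rho$, and both sides of it are $\rho$-pinned. Then, up to time reversal, the segment runs along all of $P$ within distance $C\rho^{1/4}$, and the encounter is the one at $x_2$.*

*Proof.* Each side has $n\le C\kappa\log(1/\rho)$ reflections. If $\prod c_j\le\rho$, choose weights with $\sum k_j=\log_2(1/\rho)-n$. For small $\kappa$ we obtain a pinch of size $\rho^{1/2}$.

Each arm has at most $\rho^{-1/20}(1-2^{-1/20})^{-n}$ choices of weights. It has at most $C^{n+1}$ choices of scatterers and of angles up to $\epsilon_0$. For small uniform $\kappa$, all these pinches therefore fall into $O(\rho^{-1/4})$ families of pairwise equal type. By Proposition 4.2, non-special ones occur only for a set of $\xi$ of measure $O(\rho^{1/4})$. The Borel–Cantelli lemma excludes them for almost every $\xi$.

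A special pinch has $\eta_1,\eta_3\le\rho^{1/2}$, so $|\eta|\le C\rho^{1/2}$ by (4.1). The deflections at $x_1,x_3$ are then $O(\rho^{1/4})$. ∎

Let $x^+=x_3$, and let $x^-$ be $x_1$ with its velocity reversed. Let $\Gamma^\pm$ be the forward rays from $x^\pm$ in the table $h_{0,\xi}$.

Apply Corollary 4.3 to the encounter at $x^\pm$, one side of which is pinned by $x_2$. It shows that, for large $t$, all later margins of $\Gamma^\pm$ up to time $t$, and the product of the $c_j$, are at least $e^{-2t/\kappa}$. By (E) and the chain rule there is a uniform $K$ with the following property.

**(R)** Ignore the scatterer at the initial point, and let $t$ be large. If $(x,a)$ is within $e^{-Kt}$ of $(x^\pm,0)$, the trajectory of $x$ follows $\Gamma^\pm$ up to time $t$ with margins at least $e^{-Kt}$. Its flights depend smoothly on $(x,a)$, with derivatives of order at most $5$ bounded by $e^{Kt}$.

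In particular the rays have no tangency at positive times. Hence they are disjoint and not periodic. We also need to know that they are not too repetitive.

**Lemma 4.4.** *If $\Xi$ is small, then for almost every $\xi\in\Xi$ there is no $C_2$ with the following property: for all small $r$, every sample point of $\Gamma^+$ is within $r$ of a point reached by $\Gamma^+$ or $\Gamma^-$ before time $C_2\log(1/r)$.*

*Proof.* Fix a large $T_0$. No trajectory of $h_*$ has four tangencies. By compactness, for small $\Xi$ every segment of length $T_0$ has at most three margins below some $m_0>0$.

By (E), over such a segment a small distance $r$ between two trajectories grows to at most $Cr^{1/8}$. The two trajectories can differ between reflecting and missing only at those three encounters. So two trajectories that start $r$-close stay as close as we wish during $n$ reflections once $\log(1/r)\ge C2^{Cn/T_0}$. Given one of them, the other has at most $C2^{Cn/T_0}$ possible sequences of scatterers.

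Suppose that $C_2$ exists. Sample points occur with bounded gaps. So, up to an error $\epsilon_0/2$ in the angles, the blocks of $n$ consecutive reflections of $\Gamma^+$ come from a list of at most $C2^{Cn/T_0}$ blocks with rational angles. Here blocks are taken modulo lattice translations and a common multiple of $2\pi$. If $T_0$ and then $n$ are large, the list has at most $\lambda^{-n/2}$ entries.

There are countably many such lists, so fix one. Consider the pinch marked at $x_3$ with one arm ending at $x_2$ and the other made of $kn$ reflections of $\Gamma^+$, with zero weights. It is non-special and has size $\lambda^{kn}$. It belongs to one of $\lambda^{-kn/2}$ families of pairwise equal type. By Proposition 4.2 the corresponding $\xi$ have measure $O(\lambda^{kn/2})$, which tends to zero as $k\to\infty$. ∎

## 5. Correlations near a triple tangency

Fix $\xi$ satisfying Corollary 4.3 and Lemma 4.4, and write $\mathcal C_a$ for the function $\mathcal C_Q$ of the table $h_{a,\xi}$. Put $\nu=3$ in the flow case and $\nu=2$ in the map case. Ignoring the scatterer at $x^\pm$, define
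$$B^\pm f(s)=\begin{cases}\displaystyle\int_0^\infty e^{-st}\,\partial_\theta(f\circ\varphi^t)(x^\pm)\,dt&\text{in the flow case,}\\[2mm]\displaystyle\int_0^\infty e^{-s|\sigma_{x^\pm,t}|}f(\varphi^tx^\pm)\,dt&\text{in the map case.}\end{cases}$$
By (R) there is a uniform $s_0>1$ such that, for $\operatorname{Re}s\ge s_0$, the part of the ray with clock at least $t$ contributes
$$O\big(\|f\|_1e^{-(\operatorname{Re}s-s_0)t}\big).\tag{5.1}$$

**Proposition 5.1.** *If the uniform constant $s_0$ is large enough, then as $\epsilon\to0^+$, locally uniformly in $\operatorname{Re}s\ge s_0$,*
$$\Delta_\epsilon(s):=\sum_{j=0}^4(-1)^j\binom4j\mathcal C_{(1-j)\epsilon}(s;f,g)=\epsilon^\nu\Psi(s)+O\big(\epsilon^{\nu+1/4}\|f\|_4\|g\|_4\big),$$
*where*
$$\Psi=p(s)\big(B^-\check g\cdot B^+f+B^+\check g\cdot B^-f\big).$$
*The function $p$ is holomorphic, has no zeros in $\operatorname{Re}s>0$, and does not depend on $f,g$.*

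*Proof.* Normalize $\|f\|_4=\|g\|_4=1$. Let $\beta>0$ be a small uniform constant. Choose $\rho\in2^{-\mathbb N}$ comparable to $\epsilon^\beta$, and put
$$T_*=\beta\log(1/\rho),\qquad r=\rho^{1/5}.$$
We take $\beta$ so small that $\beta<\kappa$, that $r^{1/9}\ll e^{-2KT_*}$, and that each factor $\rho^{-C}$ below is $O(\epsilon^{-1/4})$. Throughout, $|a|\le3\epsilon$. Let $\phi$ be a smooth cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

**Step 1: Cutoffs.** Insert the factor $\phi(t/T_*)-\phi(t/\tau)$ into the definition of $\mathcal C_a$. The short times removed contribute a term independent of $a$. The long times contribute $O(\epsilon^4)$ if $s_0$ is large.

Take transversal sections $\Sigma^-$ at time $\tau$ before $x_1$ and $\Sigma^+$ at time $\tau$ after $x_3$. Let $z_*\in\Sigma^-$ lie on the trajectory through $P$. A *passage* is a piece of trajectory along $P$ from a point $z\in\Sigma^-$ with $|z-z_*|<r$ to $\Sigma^+$.

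By (E), a passage stays within $Cr^{1/8}$ of $P$. By (R), all margins during the time $T_*$ before and after it are much larger than $r^{1/8}$. So a segment of length at most $T_*$ contains at most one passage or reversed passage.

Put $\omega=\phi(|z-z_*|/r)$ if the segment contains one, and $\omega=0$ otherwise. The endpoints of our segments are far from $\Sigma^\pm$, so $\omega$ is smooth on regular segments. We split the integral using $1=(1-\omega)+\omega$.

**Step 2: The part with $1-\omega$ has $C^4$ norm $O(\rho^{-C})$ in $a$.** On the manifold of regular segments, use the endpoints $q,q'$ and the parameter $a$ as local coordinates. Then
$$dx\,dt=\varrho\,dq\,dq',\qquad\varrho=|(H^{-1})_{0n}|=\frac{b_1\cdots b_n}{\det H}.$$
By §3.1, the angles and margins have bounded derivatives in these coordinates. The length and $\log\det H$ have derivatives $O(n+1)$. So the integrand $\Phi$, with its cutoffs, has derivatives $O(\rho^{-C})$ up to order four.

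We claim that near $\operatorname{supp}\Phi$ at most two margins are at most $\rho$, and that their joint differential in $(q,q')$ has a right inverse of norm $O(\rho^{-2})$. By Corollary 4.3, no such margin has both sides $\rho$-pinned. So there are at most two of them. If there are two, both outer sides are unpinned. If there is one, at least one side is unpinned.

Now prescribe variations of these margins. Solve the boundary value problem of §3.1 between the two encounters, or between the single encounter and the endpoint on the other side, held fixed. The solution is bounded. Continue it as a Jacobi field along the unpinned sides, where it grows by at most $C^n/\prod c_j\le\rho^{-2}$. This proves the claim.

For a set $S$ of these margins, let $m_S$ be the corresponding vector and $D_S$ its differential in $(q,q')$. Define
$$V=\partial_a-\sum_S\Big(\prod_{m\in S}\phi(m/\rho)\prod_{m\notin S}\big(1-\phi(m/\rho)\big)\Big)D_S^*(D_SD_S^*)^{-1}\partial_am_S .$$
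Then $Vm=0$ wherever a margin $m$ is less than $\rho/2$. The derivatives of $V$ are $O(\rho^{-C})$. So are those of $V\log c_j$, since this function vanishes where $c_j<\rho/2$. Hence the same bound holds for the derivatives of the divergence of $V$ with respect to $\varrho\,dq\,dq'\,da$.

For $\iota<\rho/2$, the function $\Pi_\iota=\prod_m(1-\phi(m/\iota))$ is annihilated by $V$. Moreover, $\Pi_\iota\Phi$ has compact support among regular segments. Integration by parts gives
$$\frac{d^k}{da^k}\int\Pi_\iota\Phi\,dx\,dt=\int\Pi_\iota\,(V+\operatorname{div}V)^k\Phi\,dx\,dt\qquad(k\le4).$$
The support has measure $O(T_*)$, so we may let $\iota\to0$. This part therefore contributes $O(\epsilon^4\rho^{-C})$ to $\Delta_\epsilon$.

**Step 3: The passages.** Replace the time cutoff by one cutoff $\phi(\cdot/T_*)$ for the time before the passage and one for the time after it. This costs $O(\epsilon^4)$. Near $x_3$ define, ignoring the scatterer there,
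$$F(x)=\int_0^\infty\phi(t/T_*)e^{-s|\sigma_{x,t}|}f(\varphi^tx)\,dt,$$
with the time in the cutoff counted from $\Sigma^+$. Define $G$ near $x_1$ in the same way from $g$ and the past.

Multiply $G$ by the cutoff $\omega$, and $F$ by a cutoff at scale $r^{1/9}$ on $\Sigma^+$. By (R), both functions have $C^4$ norm $O(\rho^{-C})$ in $(x,a)$.

By invariance of the transversal Liouville measure, the contribution of the passages is the integral over central pieces of
$$e^{-s|\sigma|}(G+G')(F+F').$$
Here $F$ and $G$ are evaluated on the last and first lines of the piece. The term $F'$ is the correction caused by a reflection near $x_3$, and it vanishes unless $\eta_3<0$. Similarly $G'$ vanishes unless $\eta_1<0$. Write
$$(G+G')(F+F')=(G+G')F+G(F+F')-GF+G'F'.$$

The first term does not involve the scatterer at $x_3$. Split it according to whether the trajectory misses or reflects at $x_1$ and at $x_2$. In each of the four cases, §3.1 shows that the two margins are coordinates ranging over a quadrant that does not depend on $a$. The integrand and the density are smooth up to the boundary of this quadrant. So the term has $C^4$ norm $O(\rho^{-C})$ in $a$.

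The second term is treated in the same way with $x_2,x_3$. For the third, use $\eta_1$ and the margin at $x_2$ as coordinates.

**Step 4: The singular term.** The product $G'F'$ is supported in $\eta_1,\eta_3<0$. By (4.1) this set is empty for $a\le0$, and lies in $|\eta|\le Ca$ for $a>0$.

The half-deflections at $x_1$ and $x_3$ are $(2|\eta_i|/R_i)^{1/2}+O(a)$, where $R_i$ is the radius of curvature at $x_i$. With $F$ evaluated at $a=0$, this gives
$$F'=\begin{cases}\pm2(2|\eta_3|/R_3)^{1/2}\,\partial_\theta F(x_3)+O(a\rho^{-C})&\text{in the flow case,}\\(e^{-s}-1)F(x_3)+O(a^{1/2}\rho^{-C})&\text{in the map case,}\end{cases}$$
and likewise for $G'$. By (5.1), the coefficients $\partial_\theta F(x_3)$ and $F(x_3)$ equal $B^+f+O(\epsilon)$ in the respective cases, after $s_0$ is increased. The corresponding coefficient of $G'$ equals $B^-\check g+O(\epsilon)$.

By Lemma 4.1, the pieces that miss at $x_2$ fill the triangle $\{\eta_1,\eta_3<0,\ L\ge0\}$ up to an area $O(a^3)$, with smooth positive density. For the pieces that reflect at $x_2$, the incoming line is within $O(a^2)$ of tangency. So they have measure $O(a^3)$.

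Scaling $\eta$ by $a$, we find that the singular term equals
$$p(s)\,a_+^\nu\,B^-\check g\cdot B^+f+O\big(a_+^{\nu+1/2}\rho^{-C}\big)$$
at the values of $a$ occurring in $\Delta_\epsilon$. Here $p(s)$ is a nonzero constant times $e^{-s|P|}$ in the flow case, and times $e^{-s|P|}(e^{-s}-1)^2$ in the map case.

The reversed passages give the same expression with $f$ and $\check g$ exchanged. Only $a=\epsilon$ is positive in $\Delta_\epsilon$, and the proposition follows. ∎

## 6. Obstructions to continuation

### 6.1. Correlations

The next lemma is the classical device behind Ostrowski's gap theorem for Dirichlet series.

**Lemma 6.1.** *Let $S(s)=\sum_k(\alpha_k+s\beta_k)e^{-st_k}$, with $t_{k+1}-t_k\ge\tau$, converge uniformly on a closed disc $\mathbb D$ of radius at least $8\pi/\tau$. If $\beta_j=0$, then $|\alpha_j|\le2\max_{\partial\mathbb D}|e^{st_j}S(s)|$.*

*Proof.* Let $\Theta(w)=\prod_{k\ne j}\big(1-w^2/(t_k-t_j)^2\big)^2$. Comparison with the product formula for $\sinh$ bounds its $n$-th Taylor coefficient by $(4\pi/\tau)^n/n!$. The operator $\Theta(-\partial_s)$ sends $e^{st_j}S$ to the constant $\alpha_j$. Now apply Cauchy's estimates at the center of $\mathbb D$. ∎

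*Proof of Theorem 1.* Fix $\mathcal U$ and one of the two clocks.

**Step 1: Choice of $A$.** Let $\mathbb D_1\subset\{\operatorname{Re}s>s_0+1\}$ be a closed disc of radius $8\pi/\tau+1$. Let $s_1=\max_{\mathbb D_1}\operatorname{Re}s$ and $L_1=s_1+3$. Let $\mathbb D_2$ be a closed disc in $\{\operatorname{Re}s\ge s_0+2L_1+2\}$.

As $A\to\infty$, the harmonic measure of $\partial\mathbb D_2$ in $\{|s|<A-1\}\setminus\mathbb D_2$ tends to $1$ uniformly on $\mathbb D_1$. Fix $A$ so that it exceeds
$$1-(13L_1+12)^{-1}\quad\text{on }\mathbb D_1.\tag{6.1}$$
This $A$ is uniform.

**Step 2: Baire's theorem.** Consider the domains $\Omega$ obtained from $\{|s|<A-1\}$ by removing finitely many disjoint closed discs in $\{\operatorname{Re}s<\frac12\}$. We require the discs to have rational centers and radii, and (6.1) to remain true in $\Omega\setminus\mathbb D_2$. Points have zero harmonic measure. So if $\mathcal C_Q$ is meromorphic in $\{\operatorname{Re}s>-A\}$, it is holomorphic and bounded on one of these countably many domains.

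The set of $(Q,f,g)$ for which $\mathcal C_Q$ extends to a given $\Omega$ with a given bound is closed, by Montel's theorem. We show that it has empty interior. The Kuratowski–Ulam theorem then gives Theorem 1, with a residual set of pairs $(f,g)$ for generic $Q$.

Suppose that the interior is not empty. By bilinearity there are an open set $U\subset\mathcal U$ and an integer $N\ge4$ such that
$$|\mathcal C_Q(s;f,g)|\le N\|f\|_N\|g\|_N\qquad(Q\in U,\ s\in\Omega)\tag{6.2}$$
for all $f,\check g$ supported in $\mathcal K$. By Proposition 3.3(a) and Lemma 3.2, the family of §5 can be chosen inside $U$.

**Step 3: Test functions.** Let $x\in\mathcal K'$ lie on one of the rays $\Gamma^\pm$. In a flow box over the section perpendicular to the ray at $x$, take $f=f_1f_0$. Here $f_1\ge0$ is a function of the flow time with integral one, and $f_0$ is a function on the section. Then
$$B^\pm f(s)=\hat f_1(s)\sum_k(\alpha_k+s\beta_k)e^{-st_k}.\tag{6.3}$$
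The $t_k$ are the clocks at which the ray crosses $\operatorname{supp}f_0$, and they are $\tau$-separated.

In the map case, $\hat f_1=1$ and $\beta_k=0$, and we choose $f_0(x)=1$. In the flow case, $\hat f_1$ is the Laplace transform of $f_1$, and we choose $f_0$ equal to the transversal position coordinate near $x$. The term belonging to $x$ then has $\beta_k=0$ and $|\alpha_k|\ge\tau$. In the flow case this holds because $|\alpha_k|$ is the value of the Jacobi field with $J(0)=0$ and $J'(0)=1$.

We can support $f$ in the ball of radius $r$ about $x$, with $\|f\|_N\le Cr^{-N-1}$.

Fix two such functions $\check g_+,\check g_-$, one on each ray. Take their supports so small that all other crossings by either ray come later than these two. Letting $s\to+\infty$ in (6.3) shows that the determinant of the $2\times2$ matrix $(B^\pm\check g_\pm)$ is not identically zero. Choose a disc $\mathbb D\subset\mathbb D_1$ of radius at least $8\pi/\tau$ on whose boundary it does not vanish.

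**Step 4: The rays must repeat themselves.** Let $x\in\mathcal K'$ lie on one of the rays, with large clock $t$, and put $r=e^{-t/(N+1)}$. We claim that one of the rays comes within $r$ of $x$ at a clock at most $t/2$.

Suppose not, and take $f$ as in Step 3. Then $\|f\|_N\le Ce^t$, and (5.1) gives $B^\pm f=O(e^{-L_1t})$ on $\mathbb D_2$. Take $g=g_\pm$ and $\epsilon=e^{-4(L_1+1)t}$. The remainder in Proposition 5.1 is then $O(\epsilon^\nu e^{-L_1t})$. Together with (6.2), this gives
$$|\Delta_\epsilon|\le C\epsilon^\nu e^{-L_1t}\ \text{ on }\mathbb D_2,\qquad|\Delta_\epsilon|\le Ce^t\ \text{ on }\Omega .$$
Note that $\epsilon^\nu e^{-L_1t}\ge e^{-(13L_1+12)t}$. By (6.1) and the subharmonicity of $\log|\Delta_\epsilon|$,
$$|\Delta_\epsilon|\le C\epsilon^\nu e^{-(L_1-2)t}\quad\text{on }\mathbb D_1 .$$

Using Proposition 5.1 again, we get $\Psi=O(e^{-(s_1+1)t})$ on $\mathbb D_1$ for both choices of $g$. Solving the $2\times2$ system gives $B^\pm f=O(e^{-(s_1+1)t})$ on $\partial\mathbb D$. Since $\hat f_1\to1$ on $\mathbb D$, Lemma 6.1 applied to (6.3) yields $\tau\le Ce^{-t}$. This is false for large $t$, which proves the claim.

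**Step 5: Conclusion.** Let $r$ be small. Start at any sample point of $\Gamma^+$ and apply the claim repeatedly, until the clock is below $(N+1)\log(2/r)$. The clock is at least halved each time, so the total displacement is at most $r$. In particular all the points remain in $\mathcal K'$. This contradicts Lemma 4.4. ∎

### 6.2. Zeta functions

Let $h_*$ have a closed polygon $\gamma$ of length $T$ and satisfy Lemma 3.2(b). Then the only closed trajectories with a tangency are the iterates of $\gamma$ and of its reverse. Let $\Lambda$ be the expanding eigenvalue of $\gamma$, computed with the tangency ignored. Let $Q_a$ be the table $h_*+au_0$, where $u_0=-1$ near the central vertex and $u_0=0$ near the other vertices.

The next lemma makes precise the bifurcation described in [H93].

**Lemma 6.2.** *Fix $k$. For small $a<0$ there is no closed trajectory near $\gamma^k$. For small $a>0$, each of the $2^k$ ways of missing or reflecting at the $k$ tangencies is realized by exactly one closed trajectory near $\gamma^k$, and this trajectory is regular.*

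*Proof.* For each choice, the cyclic system (3.1) has a unique nearby solution, smooth in $a$, by Lemma 3.1. It is a billiard trajectory exactly when its $k$ signed margins are nonnegative. These margins vanish at $a=0$, so it suffices to show that their derivatives in $a$ are positive.

If all the encounters are misses, the trajectory does not move and the margins equal $a$. Otherwise the derivative of the solution is a broken Jacobi field $J$. At each chosen reflection, it equals $-1$ in the direction of the outer normal.

Between consecutive chosen reflections, $|J|$ is convex, nonconstant, and equal to $1$ at both ends. So $|J|<1$ at the misses, whose margins have derivative at least $1-|J|>0$. Also $|J|$ decreases with nonzero slope on both sides of each chosen reflection. So the trajectory turns away from the scatterer there, by an angle with positive derivative. ∎

*Proof of Theorem 3.* A *chain* is a finite sequence of discs with rational centers and radii, each meeting the next, the first lying in the half-plane of convergence for $\mathcal U$.

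Suppose $Z_Q$ continues meromorphically along a path to a point with $\operatorname{Re}s\le0$. Moving the path slightly, we get a holomorphic continuation, bounded by some integer $N$, along a chain that ends in $\{\operatorname{Re}s<0\}$. For $Z_Q^\flat$ we get in the same way a rational $\chi'>\chi(Q)$ and a chain that ends in $\{\operatorname{Re}s<-\chi'\}$. There are countably many such data. So it suffices to show that the set $X\subset\mathcal U$ of tables with given data is nowhere dense.

Suppose $X$ is dense in an open set. The condition $\chi(Q)<\chi'$ is open. By Proposition 3.3(b) and Lemma 3.2, the open set therefore contains a table $h_*$ as above with $T$ arbitrarily large. In the case of $Z^\flat_Q$ we may also require $T^{-1}\log|\Lambda|<\chi'$.

As $a\to0$, closed trajectories of $Q_a$ of bounded length accumulate only on closed trajectories of $h_*$. The regular ones among the latter persist uniquely. The weight $|\det(I-\mathcal P)|^{-1}$ tends to zero when some $c_j$ does. By Lemma 6.2, the limits as $a\to0^+$ and $a\to0^-$ differ by
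$$W(s)=2T\sum_{k\ge1}2^ke^{-skT}\qquad\text{for }Z_{Q_a},$$
and by
$$W^\flat(s)=2T\sum_{k\ge1}\frac{e^{-skT}}{|\Lambda|^k(1-\Lambda^{-k})^2}=2T\sum_{j\ge0}\frac{j+1}{e^{sT}|\Lambda|\Lambda^j-1}\qquad\text{for }Z^\flat_{Q_a}.$$

For any given length and all small $a\ne0$, every closed trajectory of $Q_a$ up to that length is regular. So the corresponding terms of the series vary continuously near $Q_a$. Hence both one-sided limits are also limits along sequences in $X$. By Montel's theorem, $W$ (respectively $W^\flat$) continues holomorphically along the chain.

But $W$ and $W^\flat$ are meromorphic in $\mathbb C$. They have poles with spacing $2\pi/T$ on the lines $\operatorname{Re}s=T^{-1}\log2$ and $\operatorname{Re}s=-T^{-1}\log|\Lambda|$ respectively. The chain crosses the relevant line, and one of its discs meets that line in a segment whose length is bounded below independently of $T$. For large $T$ this segment contains a pole, which is a contradiction. ∎

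## 7. Difficulties for individual tables

Our proofs use Baire's theorem and perturbations supported on short arcs. They do not decide the question for a given table, or within a finite-dimensional family such as that of circular scatterers. They also give no statement about almost every table. In those settings one would have to exclude cancellation between different trajectories that become tangent at the same or nearly the same parameter. Lemma 3.2 and Proposition 4.2 do this only by using general perturbations.

We also do not locate the natural boundaries. Theorem 3 gives half-planes that the continuations cannot enter, and the constant $A$ in Theorem 1 is presumably far from optimal.

## References

[BDL18] V. Baladi, M. Demers, C. Liverani, *Exponential decay of correlations for finite horizon Sinai billiard flows*, Invent. Math. 211 (2018).

[BM17] M. Bialy, A. Mironov, *Angular billiard and algebraic Birkhoff conjecture*, Adv. Math. 313 (2017).

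[BCC23] O. Butterley, G. Canestrari, R. Castorrini, *Discontinuities cause essential spectrum on surfaces*, arXiv:2306.00484.

[BCJ22] O. Butterley, G. Canestrari, S. Jain, *Discontinuities cause essential spectrum*, arXiv:2205.12607.

[BL07] O. Butterley, C. Liverani, *Smooth Anosov flows: correlation spectra and stability*, J. Mod. Dyn. 1 (2007).

[CP22] Y. Chaubet, V. Petkov, *Dynamical zeta functions for billiards*, arXiv:2201.00683.

[CM06] N. Chernov, R. Markarian, *Chaotic Billiards*, Amer. Math. Soc., 2006.

[DSW24] B. Delarue, P. Schütte, T. Weich, *Resonances and weighted zeta functions for obstacle scattering via smooth models*, Ann. Henri Poincaré 25 (2024).

[DL26] M. Demers, C. Liverani, *Recent progress in the application of transfer operators to dispersing billiards*, arXiv:2606.10155.

[DeZ11] M. Demers, H.-K. Zhang, *Spectral analysis of the transfer operator for the Lorentz gas*, J. Mod. Dyn. 5 (2011).

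[DZ16] S. Dyatlov, M. Zworski, *Dynamical zeta functions for Anosov flows via microlocal analysis*, Ann. Sci. Éc. Norm. Supér. 49 (2016).

[DZ17] S. Dyatlov, M. Zworski, *Ruelle zeta function at zero for surfaces*, Invent. Math. 210 (2017).

[FS11] F. Faure, J. Sjöstrand, *Upper bound on the density of Ruelle resonances for Anosov flows*, Comm. Math. Phys. 308 (2011).

[GLP13] P. Giulietti, C. Liverani, M. Pollicott, *Anosov flows and dynamical zeta functions*, Ann. of Math. 178 (2013).

[H93] K. T. Hansen, *Symbolic dynamics III. Bifurcations in billiards and smooth potentials*, arXiv:chao-dyn/9301005.

[K26] A. Kangabire, *Trace formula for billiard flow on surfaces with concave boundary*, arXiv:2609.22571.

[O19] O. V. Osterman, *On the density of dispersing billiard systems with singular periodic orbits*, arXiv:1910.10290.

[PS17] V. Petkov, L. Stoyanov, *Geometry of the Generalized Geodesic Flow and Inverse Spectral Problems*, 2nd ed., Wiley, 2017.

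[S67] S. Smale, *Differentiable dynamical systems*, Bull. Amer. Math. Soc. 73 (1967).

[TR98] D. Turaev, V. Rom-Kedar, *Elliptic islands appearing in near-ergodic flows*, Nonlinearity 11 (1998).
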